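\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{}[section]
\newcommand{\Proof}{\noindent{\bf Proof.}\ \ }
\newcommand{\bbox}{\quad\rule{4pt}{8pt}\bigbreak}
\newcommand{\step}[2]{\medskip\noindent(#1) {\em #2}\medskip\par\noindent}
\newcommand{\vep}{\varepsilon}
\newcommand{\erh}{Erd\H{o}s--Hajnal}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}

\title{All caterpillars satisfy Erd\H{o}s--Hajnal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph $H$ has the \erh{} property if every $n$-vertex graph with no induced copy of $H$ has a
clique or stable set of size $n^{\Omega(1)}$. Nguyen, Scott and Seymour showed that paths come close
to having this property, and it has recently been proved that they do have it. We prove that every
caterpillar has the \erh{} property, and so does every chain (in the sense of Chudnovsky, Kim, Oum
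and Seymour). The main tool applies to every excluded graph: to prove the \erh{} property, it
suffices to find polynomially many, polynomially large sets of vertices such that each two are
nearly complete or nearly anticomplete, in any pattern whatever.
\end{abstract}

\section{Introduction}

We say that $G$ {\em contains} $H$ if some induced subgraph of $G$ is isomorphic to $H$, and
otherwise $G$ is {\em $H$-free}. A class of graphs has the {\em \erh{} property} if, for some $c>0$,
each of its members $G$ has a clique or stable set of size at least $|G|^c$. A graph $H$ has the
property if the class of $H$-free graphs does. Erd\H{o}s and Hajnal~\cite{EH77,EH89} proposed:

\begin{thm}\label{conj}
{\bf Conjecture: }All graphs have the \erh{} property.
\end{thm}

For general $H$, the best bound known is $2^{c\sqrt{\log |G|\log\log |G|}}$, due to Buci\'c, Nguyen,
Scott and Seymour~\cite{density1}. Alon, Pach and Solymosi~\cite{aps} showed that the property is
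preserved by {\em substitution}, that is, by replacing a vertex $v$ of one graph with a second graph,
all of whose vertices are joined to the neighbours of $v$.

Paths have been the main test case. Nguyen, Scott and Seymour settled the five-vertex
path~\cite{density7}, and for longer paths they proved~\cite{density5}:

\begin{thm}\label{near}
If $P$ is a path, then $P$-free graphs $G$ have cliques or stable sets of size
$2^{(\log |G|)^{1-o(1)}}$.
\end{thm}

They also remarked that their argument extends to caterpillars. (A tree is a {\em caterpillar} if
deleting its leaves yields a path or the null graph.) Very recently the $o(1)$ was removed for paths,
independently by Nguyen~\cite{nguyen} and by Huang, Zhou and Zhou~\cite{hzz}; a further proof, by a
team at Google, is reported in~\cite{nguyen}.

\begin{thm}\label{paths}
Every path has the \erh{} property.
\end{thm}

Nguyen obtained two more families. One consists of the subdivided claws $S_{1,2,t}$, with legs of
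lengths $1$, $2$ and $t$. The other consists of the graphs $S'_{1,2,t}$, obtained from these by
joining the neighbours of the centre on the first two legs. The case $t=2$ is due to Huang, Ju and
Zhou~\cite{hjz}. As far as we know, the only trees known to satisfy \ref{conj} are those that arise
from paths and the trees $S_{1,2,t}$ by substitution. Our main result allows leaves anywhere along
the path:

\begin{thm}\label{main}
Every caterpillar has the \erh{} property.
\end{thm}

The method also extends \ref{paths} in a second direction. Following Chudnovsky, Kim, Oum and
Seymour~\cite{ckos}, call a graph a {\em chain} if its vertices can be numbered $v_1,\ldots,v_n$ so
that for each $i<n$, the vertex $v_{i+1}$ is either the unique neighbour or the unique non-neighbour
of $v_i$ among $v_{i+1},\ldots,v_n$. The choice may vary freely with $i$.

\begin{thm}\label{chains}
Every chain has the \erh{} property.
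\end{thm}

Paths and their complements are chains. So are $S_{1,2,t}$ and $S'_{1,2,t}$: list the leg of length
$t$ from its far end, then the centre, then the leg of length two from its far end, and then the
remaining vertex. Thus \ref{chains} includes all the results just mentioned. Our proofs do not rely on
any of them.

For $\vep>0$, a set $S\subseteq V(G)$ is {\em $\vep$-sparse} if each of its vertices has at most
$\vep|S|$ neighbours in $S$. It is {\em $(1-\vep)$-dense} if it is $\vep$-sparse in the complement of
$G$, and {\em $\vep$-restricted} if it is one or the other. We use the same words for $G$ when
$S=V(G)$. A {\em copy} of $H$ in $G$ is an isomorphism from $H$ to an induced subgraph of $G$. We
need the following theorems, of R\"odl~\cite{rodl} and of Buci\'c, Fox and Pham~\cite{bfp}
respectively.

\begin{thm}\label{rodl}
For every graph $H$ and every $\vep\in(0,\frac12)$ there exists $\delta>0$ such that each $H$-free
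graph $G$ has an $\vep$-restricted set of size at least $\delta|G|$.
\end{thm}

\begin{thm}\label{viral}
If $H$ has the \erh{} property, then there exists $d>0$ such that for all $\vep\in(0,\frac12)$, each
graph $G$ with fewer than $(\vep^d|G|)^{|H|}$ copies of $H$ has an $\vep$-restricted set of size at
least $\vep^d|G|$.
\end{thm}

By \ref{main}, \ref{chains} and \ref{viral}, we may take $\delta=\vep^d$ in \ref{rodl} whenever $H$
is a caterpillar or a chain. This proves the conjecture of Fox and Sudakov~\cite{fs} for these
graphs. The bound for paths in~\cite{density5} was $\delta=\vep^{c(\log(1/\vep))^\alpha}$, for any
fixed $\alpha>0$.

Both \ref{main} and \ref{chains} rest on a result that makes no assumption about the excluded graph.
A class of graphs is {\em hereditary} if it is closed under isomorphism and taking induced subgraphs,
and {\em proper} if some graph does not belong to it.

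\begin{thm}\label{transfer}
Let $\cG$ be a proper hereditary class. Suppose there exists $d\ge1$ such that for all
$\vep\in(0,\frac12)$, each $G\in\cG$ with $|G|\ge\vep^{-d}$ has at least $1/\vep$ disjoint sets of
vertices, each of size at least $\vep^d|G|$, such that the edge density between any two of them is at
most $\vep$ or at least $1-\vep$. Then $\cG$ has the \erh{} property.
\end{thm}

The point is that the pattern of dense and sparse pairs is arbitrary. The argument of Fox, Pach and
Suk~\cite{fps} derives a bound as in \ref{near} from this hypothesis. A polynomial bound was deduced
from hypotheses of this kind in~\cite{density6,density7,hjz,nguyen,hzz}, in each case by using the
structure of the particular graphs being excluded.

We have not been able to extend \ref{main} to all trees, and we say more about this in
section~\ref{remarks}. Section~\ref{blockades} reduces \ref{main} and \ref{chains} to finding
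caterpillars and chains in graphs that have few ``near-twins'', and section~\ref{growing} finds them.
Sections~\ref{doubles} and~\ref{flipping} prove \ref{transfer}, and can be read independently of
section~\ref{growing}.

All graphs are finite and simple. We write $|G|$ for $|V(G)|$, $N(v)$ for the set of neighbours of
$v$, and $[n]$ for $\{1,\ldots,n\}$. Two disjoint sets are {\em complete} to each other if all pairs
between them are edges, and {\em anticomplete} if none are.

\section{Blockades}\label{blockades}

A {\em $(k,w)$-blockade} in $G$ is a sequence of at least $k$ disjoint nonempty subsets of $V(G)$,
called {\em blocks}, each of size at least $w$. It is {\em complete} ({\em anticomplete}) if its
blocks are pairwise complete (anticomplete). Two blocks $X,Y$ form an {\em $\vep$-pure} pair if the
number of edges between them is at most $\vep|X||Y|$ or at least $(1-\vep)|X||Y|$, and a blockade is
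{\em $\vep$-pure} if all its pairs are. Adapting a term from~\cite{nguyen}, we call a class
{\em pure} if for some $d\ge1$ and all $\vep\in(0,\frac12)$, each member $G$ with $|G|\ge\vep^{-d}$ has
an $\vep$-pure $(1/\vep,\vep^d|G|)$-blockade. In this language, \ref{transfer} says that proper
hereditary pure classes have the \erh{} property.

Pure blockades can be made from vertices with similar neighbourhoods. Let $0<x<1$ and $K\ge2$. For
$u,v\in B\subseteq V(G)$, the {\em distance} between $u$ and $v$ in $B$ means the number of vertices
of $B$ adjacent to exactly one of them. This satisfies the triangle inequality. We say that
\begin{itemize}
\item $u,v$ are {\em near-twins in $B$} if their distance in $B$ is at most $x|B|$ (possibly $u=v$);
\item $u$ is {\em crowded in $B$} if it has at least $x^{2K}|G|$ near-twins in $B$;
\item $B$ is {\em large} if $|B|\ge x^K|G|$; and
\item $G$ is {\em $(x,K)$-diverse} if $|G|\ge x^{-3K}$ and, for every large set $B$, fewer than half
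of the vertices of $B$ are crowded in $B$.
\end{itemize}
The next lemma is the clustering argument that Lov\'asz and Szegedy~\cite{ls} and Fox, Pach and
Suk~\cite{fps} used for graphs of bounded VC-dimension.

\begin{thm}\label{cluster}
Let $K\ge2$, $\vep\in(0,\frac12)$ and $x=\vep^2/64$. If $|G|\ge x^{-3K}$ and $G$ is not
$(x,K)$-diverse, then $G$ has an $\vep$-pure $(1/\vep,x^{3K}|G|)$-blockade.
\end{thm}
\Proof
Let $B$ be a large set in which at least half of the vertices are crowded. Put $M=x^{2K}|G|$ and
$m=\lceil x^{3K}|G|\rceil$, so that $m\le 2x^{3K}|G|\le M/4$. Take a maximal set of crowded vertices
whose pairwise distances in $B$ exceed $2x|B|$. Their sets of near-twins are disjoint, so there are
at most $|B|/M$ of them. Hence the crowded vertices can be partitioned into at most $|B|/M$ parts,
each of diameter at most $4x|B|$. Cut each part into blocks of size $m$, discarding fewer than $m$ of
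its vertices. At most $|B|/4$ vertices are discarded, so the number $n$ of blocks satisfies
$nm\ge|B|/4$. In particular $n\ge x^{-2K}/8\ge2/\vep$.

Consider the triples $(u,u',w)$ where $u,u'$ lie in one block, $w$ lies in another, and $w$ is
adjacent to exactly one of $u,u'$. There are at most $nm^2\cdot4x|B|\le16xn^2m^3$ of them. Suppose
that blocks $X,Y$ do not form an $\vep$-pure pair, and choose $u,u'\in X$ and $w,w'\in Y$
independently at random. With probability at least $2\vep(1-\vep)\ge\vep$, exactly one of $uw,u'w'$
is an edge, and then $(u,u',w)$ or $(w,w',u')$ is one of our triples. So at least $\vep m^3$ of the
triples lie in $X\cup Y$. It follows that at most $16xn^2/\vep=\vep n^2/4$ pairs of blocks are not
$\vep$-pure. By Tur\'an's theorem, some $n/(\vep n/2+1)\ge1/\vep$ or more of the blocks form an
$\vep$-pure blockade. This proves \ref{cluster}.~\bbox

\begin{thm}\label{criterion}
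Let $\cG$ be a proper hereditary class, and let $K\ge2$. If for all sufficiently small $x>0$ no member
of $\cG$ is $(x,K)$-diverse, then $\cG$ has the \erh{} property.
\end{thm}
\noindent{\bf Proof (assuming \ref{transfer}).}\ \
Choose an integer $r\ge1$ such that the hypothesis holds for all $x\le4^{-r}$. Given
$\vep\in(0,\frac12)$, apply \ref{cluster} with $\vep^r$ in place of $\vep$. Then
$\vep^{2r+6}\le x\le4^{-r}$, so $\cG$ is pure, with $d=3K(2r+6)$. The result follows from
\ref{transfer}.~\bbox

Let us say that a graph $H$ is {\em forced} if there exists $K\ge2$ such that for all sufficiently
small $x>0$, every $(x,K)$-diverse graph contains $H$. By \ref{criterion}, forced graphs have the
\erh{} property.

For $k\ge0$ and $t\ge1$, let $F_{k,t}$ be obtained from a path with vertices $p_1,\ldots,p_{k+t}$ in
order by attaching one new leaf to each of $p_1,\ldots,p_k$. Thus $F_{k,t}$ has a bare tail of $t$
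vertices, and $F_{0,t}$ is a path. In the next section we prove:

\begin{thm}\label{chainforced}
Every chain is forced.
\end{thm}

\begin{thm}\label{catforced}
Let $k,t\ge1$. If $F_{k-1,2}$ has the \erh{} property, then $F_{k,t}$ is forced.
\end{thm}

\noindent{\bf Proof of \ref{main} and \ref{chains} (assuming \ref{transfer}, \ref{chainforced} and
\ref{catforced}).}\ \
Statement \ref{chains} follows from \ref{chainforced} and \ref{criterion}. In particular, $F_{0,t}$
has the \erh{} property for all $t$. By \ref{catforced}, \ref{criterion} and induction on $k$, so does
$F_{k,t}$ for all $k,t$. Every caterpillar is an induced subgraph of a graph obtained from some
$F_{k,1}$ by substituting stable sets for leaves, and so \ref{main} follows from the theorem of Alon,
Pach and Solymosi.~\bbox

\section{Growing a caterpillar}\label{growing}

Throughout this section, $K\ge10$, the number $x>0$ is small enough that $x\le1/64$ and
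$e^{-1/(4x)}\le x^{4K}$, and $G$ is an $(x,K)$-diverse graph. The value of $K$ will be specified in
the proofs of \ref{chainforced} and \ref{catforced}.

\begin{thm}\label{norestricted}
No large set is $x^2$-restricted.
\end{thm}
\Proof
If $B$ is large and $x^2$-restricted, any two of its vertices have distance at most
$2x^2|B|+2\le x|B|$ in $B$. So they are all crowded in $B$, a contradiction.~\bbox

For disjoint $S,B\subseteq V(G)$, the {\em $S$-classes} of $B$ are the classes of the equivalence
relation on $B$ of having the same set of neighbours in $S$. Suppose that $|S|\le x^{-2}$ and
$B\ne\emptyset$. The pair $(S,B)$ is
\begin{itemize}
\item {\em sharp} if every $S$-class of $B$ has at most $x^4|B|$ vertices; and
\item {\em fine} if $B$ is large and every $S$-class of $B$ has at most $2x^{2K}|G|$ vertices.
\end{itemize}
Every fine pair is sharp, and if $(S,B)$ is sharp then $S\ne\emptyset$. We obtain fine pairs by
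sampling.

\begin{thm}\label{sample}
Let $B$ be large, let $Z$ be the set of vertices of $B$ that are not crowded in $B$, and let
$C\subseteq B$ with $|C|\le x|B|/2$. If $Z\cap C$ is large, then $(S,Z\cap C)$ is fine for some
$S\subseteq B\setminus C$.
\end{thm}
\Proof
Let $M=x^{2K}|G|$, and form $S$ by choosing $\lfloor x^{-2}\rfloor$ vertices of $B\setminus C$
independently at random. Call an ordered pair of vertices of $Z\cap C$ {\em bad} if they lie in the
same $S$-class but are not near-twins in $B$. If $u,v$ are not near-twins in $B$, then at least
$x|B|/2$ vertices of $B\setminus C$ are adjacent to exactly one of them. So $(u,v)$ is bad with
probability at most
$$(1-x/2)^{\lfloor x^{-2}\rfloor}\le e^{-1/(4x)}\le x^{4K}.$$
Hence we can choose $S$ with at most $M^2$ bad pairs. Each vertex of $Z$ has fewer than $M$
near-twins in $B$, so an $S$-class with more than $2M$ vertices would include more than $2M^2$ bad
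pairs. This proves \ref{sample}.~\bbox

Taking $B=V(G)$ and $C\subseteq Z$ with $|C|=\lfloor x|G|/2\rfloor$, we deduce:

\begin{thm}\label{start}
There is a fine pair $(S,B)$ with $|B|\ge x^2|G|$.
\end{thm}

We will grow a path in the manner of Gy\'arf\'as~\cite{gyarfas}. The brushes of~\cite{density5} and
the bookkeeping blockades of~\cite{nguyen} are earlier adaptations of his argument to this problem.
Here each vertex of the path will be selected from a set of at most $x^{-2}$ candidates, and the
selection is postponed until the end. The next lemma passes from one set of candidates to the next.

\begin{thm}\label{advance}
Let $(S,B)$ be sharp, with $|B|\ge x^{K-8}|G|$. Then there exist $T\subseteq S$ and a fine pair
$(S',B')$, with $S',B'\subseteq B$ and $|B'|\ge x^8|B|$, such that $T$ is anticomplete to $B'$ and
every vertex of $S'$ has a neighbour in $T$. The same holds with ``complete'' and ``non-neighbour'' in
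place of ``anticomplete'' and ``neighbour''.
\end{thm}
\Proof
We prove the first assertion. For the second, exchange edges and non-edges between $S$ and $B$ in the
argument. Let $s=|S|$. There are an integer $p$ and a set $A\subseteq B$ with
$|A|\ge|B|/(s+1)\ge x^2|B|/2$, such that every vertex of $A$ has exactly $p$ non-neighbours in $S$.
The set $A$ is large. Let $Z$ be the set of its vertices that are not crowded in $A$, so that
$|Z|\ge|A|/2$. For $T\subseteq S$, let $C_T$ be the set of vertices of $A$ with no neighbour in $T$.
Choose $T$ maximal such that
$$|Z\cap C_T|\ge\left(\frac12-\frac{|T|}{4s}\right)|C_T|
\qquad\text{and}\qquad |C_T|\ge\frac{x|A|}{8s^2}.$$
(The empty set satisfies both conditions.)

\step{1}{$|C_T|\le x|A|/2$.}
Suppose not. Every $S$-class of $B$ has size at most $x^4|B|\le2x^2|A|\le x|A|/2$, so $C_T$ meets
more than one class, and therefore $|T|<p$. Let $\lambda=\frac12-\frac{|T|+1}{4s}>0$, and for
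$U\subseteq S$ define $g(U)=|Z\cap C_U|-\lambda|C_U|$. Then $g(T)\ge|C_T|/(4s)$. Each vertex of $C_T$
belongs to $C_{T\cup\{w\}}$ for exactly $p-|T|$ vertices $w\in S\setminus T$, and so
$$\sum_{w\in S\setminus T}g(T\cup\{w\})=(p-|T|)\,g(T)\ge\frac{|C_T|}{4s}.$$
Hence $g(T\cup\{w\})\ge|C_T|/(4s^2)\ge x|A|/(8s^2)$ for some $w\in S\setminus T$. But then
$T\cup\{w\}$ satisfies both conditions, contrary to the maximality of $T$. This proves (1).

\medskip

Let $B'=Z\cap C_T$. Since $s\le x^{-2}$,
$$|B'|\ge|C_T|/4\ge x^5|A|/32\ge x^7|B|/64\ge x^8|B|,$$
and in particular $B'$ is large. By (1) and \ref{sample} applied to $A$ and $C_T$, there exists
$S'\subseteq A\setminus C_T$ such that $(S',B')$ is fine. By the definition of $C_T$, the set $T$ is
anticomplete to $B'$, and each vertex of $S'$ has a neighbour in $T$. This proves
\ref{advance}.~\bbox

\noindent{\bf Proof of \ref{chainforced}.}\ \
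Let $H$ be a chain, numbered $v_1,\ldots,v_n$ as in the definition, and take $K=8n+2$. Let
$(S_1,B_1)$ be as in \ref{start}. For $i=1,\ldots,n-1$, apply \ref{advance} to $(S_i,B_i)$ to obtain
$T_i\subseteq S_i$ and a fine pair $(S_{i+1},B_{i+1})$ with $|B_{i+1}|\ge x^{8i+2}|G|$. We use the
first assertion of \ref{advance} if $v_iv_{i+1}\in E(H)$, and the second otherwise.

Choose $u_n\in S_n$. For $i=n-1,\ldots,1$, choose $u_i\in T_i$ adjacent to $u_{i+1}$ if and only if
$v_iv_{i+1}\in E(H)$. The vertices $u_{i+2},\ldots,u_n$ all belong to $B_{i+1}$. So $u_i$ is adjacent
to none of them if $v_iv_{i+1}\in E(H)$, and to all of them otherwise. Since $S_1,\ldots,S_n$ are
disjoint, the map $v_i\mapsto u_i$ is a copy of $H$. This proves \ref{chainforced}.~\bbox

To hang a leaf on a vertex of the path, we would like to find a vertex $\ell$ that is adjacent to all
the current candidates and to nothing that comes later. This may be impossible. But in that case some
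candidate has almost no neighbours in a copy of a smaller caterpillar, and that will be just as good.
(Counting the ways to extend a copy by a leaf is an idea from~\cite{density4}.)

\begin{thm}\label{leaf}
Let $J$ be a graph with the \erh{} property, and let $q$ be a vertex of $J$ with a unique neighbour
$p$. There exists $a>0$, depending only on $J$, such that for every fine pair $(S,B)$ with
$|B|\ge x^{K-a}|G|$, either:
\begin{itemize}
\item[(a)] there exist $\ell\in B$ and $B^*\subseteq B\setminus\{\ell\}$ with $|B^*|\ge x^a|B|$, such
that $\ell$ has no neighbour in $B^*$ and $(S\cap N(\ell),B^*)$ is sharp; or
\item[(b)] there exist a copy $\phi$ of $J\setminus q$ in $G[B]$, nonadjacent vertices
$q_1,q_2\in B$ each of which extends $\phi$ to a copy of $J$, and $w\in S$, such that $w$ is adjacent
to $q_1$ and not to $q_2$, and $w$ has no neighbour in the image of $\phi$ except possibly $\phi(p)$.
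\end{itemize}
\end{thm}
\Proof
Let $d$ be given by \ref{viral} for $J$, and let $a=(2d+4)|J|$. Every subset of $B$ of size at least
$x^a|B|$ is large. By \ref{norestricted} and \ref{viral} with $\vep=x^2$, there are at least
$(x^{2d}|B|)^{|J|}$ copies of $J$ in $G[B]$. Hence there is a copy $\phi$ of $J\setminus q$ in $G[B]$
such that the set $Y$ of vertices in $B$ extending it to a copy of $J$ has size at least
$x^{2d|J|}|B|$.

Suppose that (a) fails. Consider in turn each vertex $\ell\ne\phi(p)$ in the image of $\phi$. It has
no neighbour in $Y$, so $(S\cap N(\ell),Y)$ is not sharp, and we replace $Y$ by one of its
$(S\cap N(\ell))$-classes of size more than $x^4|Y|$. Throughout this process $|Y|\ge x^a|B|$. At the
end, each vertex of $S$ that has a neighbour other than $\phi(p)$ in the image of $\phi$ is adjacent
to all of $Y$ or to none of it.

By \ref{norestricted}, some vertex of $Y$ has more than $x^2|Y|\ge2x^{2K}|G|$ non-neighbours in $Y$.
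Since $(S,B)$ is fine, there are nonadjacent $q_1,q_2\in Y$ in different $S$-classes. After exchanging
them if necessary, some $w\in S$ is adjacent to $q_1$ and not to $q_2$. Then (b) holds. This proves
\ref{leaf}.~\bbox

In outcome (b) we do not know whether $w$ is adjacent to $\phi(p)$. The two possibilities give paths
of different lengths, and the bare tail of $F_{k,t}$ is there to absorb the difference.

\medskip

\noindent{\bf Proof of \ref{catforced}.}\ \
Let $a$ be given by \ref{leaf} for $J=F_{k-1,2}$, with $p=p_k$ and $q=p_{k+1}$. Let $n=k+t$ and
$K=(a+8)n+2$, and suppose that $G$ is $F_{k,t}$-free. For $i=1,\ldots,n$ we construct a fine pair
$(S_i,B_i)$ with $|B_i|\ge x^{(a+8)(i-1)+2}|G|$, and a sharp pair $(S_i^*,B_i^*)$ with
$S_i^*\subseteq S_i$, $B_i^*\subseteq B_i$ and $|B_i^*|\ge x^a|B_i|$, such that:
\begin{itemize}
\item if $i>t$, there exists $\ell_i\in B_i\setminus B_i^*$ adjacent to every vertex of $S_i^*$ and to
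no vertex of $B_i^*$; and
\item if $i<n$, then $S_{i+1},B_{i+1}\subseteq B_i^*$, and there exists $T_i\subseteq S_i^*$
anticomplete to $B_{i+1}$, such that every vertex of $S_{i+1}$ has a neighbour in $T_i$.
\end{itemize}
We obtain $(S_1,B_1)$ from \ref{start}, and we obtain $T_i$ and $(S_{i+1},B_{i+1})$ by applying
\ref{advance} to $(S_i^*,B_i^*)$. For $i\le t$ we take $(S_i^*,B_i^*)=(S_i,B_i)$. It remains to define
$(S_i^*,B_i^*)$ when $i>t$ and $(S_i,B_i)$ has been constructed. Choosing neighbours backwards, as in
the proof of \ref{chainforced}, shows:

\step{1}{For each $u_i\in S_i$ there is an induced path with vertices $u_1,\ldots,u_i$ in order, where
$u_j\in T_j$ for all $j<i$. This path is disjoint from $B_i$, and $\{u_1,\ldots,u_{i-1}\}$ is
anticomplete to $B_i$.}
Apply \ref{leaf} to $(S_i,B_i)$. Suppose that (b) holds, and take the path of (1) with $u_i=w$. If $w$
is adjacent to $\phi(p_k)$, consider the path
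$$\phi(p_1),\ldots,\phi(p_k),w,u_{i-1},\ldots,u_1,$$
and otherwise consider the path
$$\phi(p_1),\ldots,\phi(p_k),q_1,w,u_{i-1},\ldots,u_1.$$
In either case the path is induced, and it has at least $t$ vertices after $\phi(p_k)$. The copy
$\phi$ supplies leaves at $\phi(p_1),\ldots,\phi(p_{k-1})$, and $q_2$ is a leaf at $\phi(p_k)$. So $G$
contains $F_{k,t}$, a contradiction. Thus (a) holds, and it provides $\ell_i$, $B_i^*$ and
$S_i^*=S_i\cap N(\ell_i)$. This completes the construction.

Choose $u_n\in S_n^*$, and let $u_1,\ldots,u_n$ be as in (1). For $i>t$, the vertex $\ell_i$ is
adjacent to $u_i$, since $u_i\in S_i^*$. It is not adjacent to $u_j$ for $j<i$, since
$\ell_i\in B_{j+1}$. It is not adjacent to $u_j$ or $\ell_j$ for $j>i$, since these belong to $B_i^*$.
So $u_1,\ldots,u_n,\ell_{t+1},\ldots,\ell_n$ induce a copy of $F_{k,t}$, a contradiction. This proves
\ref{catforced}.~\bbox

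\section{Doubles}\label{doubles}

We now turn to \ref{transfer}. In this section and the next, $\cG$ is a proper hereditary class that
is pure. A graph is {\em $\cF$-free} if it contains no member of the set $\cF$. Call $\cF$
{\em unavoidable} if the class of $\cF$-free members of $\cG$ has the \erh{} property, and call a graph
$H$ unavoidable if $\{H\}$ is. Our aim is to show that every graph is unavoidable. We need two ways of
making new unavoidable sets. The first is the theorem of Alon, Pach and Solymosi~\cite{aps}; we recall
their proof, to show that it works inside $\cG$.

\begin{thm}\label{substitution}
If $J_1,J_2$ are unavoidable, then so is the graph $J$ obtained by substituting $J_2$ for a vertex $v$
of $J_1$.
\end{thm}
\Proof
Let $G\in\cG$ be $J$-free with $n$ vertices, and let $h=|J_1|$ and $m=\lceil n^{1/(2h)}\rceil$. If some
$m$-vertex induced subgraph is $J_1$-free, it has a clique or stable set of size polynomial in $n$.
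Otherwise there are at least $\binom nh/\binom mh\ge(n/m)^h$ copies of $J_1$ in $G$. Then some copy of
$J_1\setminus v$ is extended to a copy of $J_1$ by at least $n/m^h\ge2^{-h}n^{1/2}$ vertices. These
vertices induce a $J_2$-free graph, and again there is a clique or stable set of polynomial
size.~\bbox

A {\em double} of a graph $Q$ is any graph obtained from $Q$ by adding a new vertex $u'$ for each
$u\in V(Q)$, and one further vertex $r$, called the {\em root}, in such a way that:
\begin{itemize}
\item for all distinct $u,v\in V(Q)$, $u'$ is adjacent to $v$ if and only if $u$ is adjacent to $v$;
and
\item $N(r)$ equals either $V(Q)$ or $\{u':u\in V(Q)\}$.
\end{itemize}
There is no condition on the pairs $uu'$ or $u'v'$. Doubles are a symmetric version of the
``two-labeled lifts'' of Huang, Zhou and Zhou~\cite{hzz}. The proof of the next result follows the
iterative sparsification scheme of~\cite{density4,density6,density7}, in the form used
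in~\cite{hjz,hzz}.

\begin{thm}\label{double}
If $\cF$ is unavoidable, then so is the set $\cF^+$ of all doubles of members of $\cF$.
\end{thm}
\Proof
Let $d\ge1$ be as in the definition of ``pure'' for $\cG$. Choose $c>0$ such that every $\cF$-free
$G\in\cG$ has a clique or stable set of size at least $|G|^c$. Put $b=1+3/c$, $a=5(d+1)(b+1)$ and
$y_0=2^{-10}$. Let $\cG'$ be the class of $\cF^+$-free members of $\cG$.

\step{1}{Let $0<y\le y_0$, and let $F\in\cG'$ be $2y$-sparse, with $|F|\ge y^{-a}$. Then either $F$ has
a $y^2$-restricted set of size at least $y^a|F|$, or there are anticomplete sets $X,Y\subseteq V(F)$
with $|X|\ge y^a|F|$ and $|Y|\ge(1-6y)|F|$.}
Let $k=\lceil y^{-b}\rceil\le y^{-b-1}$, $\vep=k^{-5}$ and $m=\lceil\vep^{d+1}|F|\rceil$. Since
$\vep^{d+1}|F|\ge y^a|F|\ge1$, we have $2m\le\vep^d|F|$ and $km\le y|F|$. Take $k$ blocks of an
$\vep$-pure $(1/\vep,\vep^d|F|)$-blockade in $F$. Let $P$ be the graph on $[k]$ in which $i,j$ are
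adjacent if the edge density between the $i$th and $j$th blocks is at least $1-\vep$. A pair of
vertices, from the $i$th and $j$th blocks where $i\ne j$, is {\em wrong} if its adjacency in $F$
differs from that of $i,j$ in $P$.

By choosing at random, we can shrink each block to size $2m$ so that at most
$\binom k2\vep(2m)^2\le m^2/k^2$ wrong pairs remain. Then keep from each block the $m$ vertices that
are in the fewest wrong pairs. This gives blocks $B_1,\ldots,B_k$ of size $m$, in which each vertex is
in at most $m/k^2$ wrong pairs. We can greedily choose one vertex from each $B_i$ so that no two form
a wrong pair. Thus $F$ contains $P$, and so $P\in\cG$.

For each vertex $v\notin B_1\cup\cdots\cup B_k$, let $I(v)$ be the set of $i\in[k]$ with
$1\le|N(v)\cap B_i|\le m/2$. Choose $z_i'\in B_i\cap N(v)$ for each $i\in I(v)$. Then choose
$z_i\in B_i\setminus N(v)$ for each $i\in I(v)$ in turn, so that $z_i$ forms no wrong pair with any
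$z_j'$ or with any earlier $z_j$. This is possible because at most $2k\cdot m/k^2<m/2$ vertices are
excluded. The chosen vertices, together with $v$, induce a double of $P[I(v)]$. Consequently $P[I(v)]$
is $\cF$-free.

Suppose that $|I(v)|\ge yk$ for some $v$. Then $P$ has a clique or stable set $R$ with
$|R|\ge(yk)^c\ge y^{-3}$. Let $U=\bigcup_{i\in R}B_i$. Each vertex of $U$ has at most $2m\le y^2|U|$
non-neighbours in $U$ if $R$ is a clique, and at most that many neighbours in $U$ if $R$ is stable. So
$U$ is $y^2$-restricted, and $|U|\ge m\ge y^a|F|$, as required.

We may therefore assume that $|I(v)|<yk$ for all $v$. Then some $i$ belongs to $I(v)$ for at most
$y|F|$ vertices $v$. Since $F$ is $2y$-sparse, at most $4y|F|$ vertices have more than $m/2$ neighbours
in $B_i$. Since also $km\le y|F|$, at least $(1-6y)|F|$ vertices lie outside the blocks and have no
neighbour in $B_i$. Taking $X=B_i$ proves (1).

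\medskip

The same argument, with edges and non-edges exchanged, shows that (1) holds for $(1-2y)$-dense graphs,
with ``complete'' in place of ``anticomplete''.

\step{2}{Let $0<y\le y_0$, and let $F\in\cG'$ be $y$-restricted, with $|F|\ge2y^{-a}$. Then $F$ has
either a $y^2$-restricted set of size at least $y^{a+1}|F|$, or a complete or anticomplete
$(y^{-1/2},y^{a+1}|F|)$-blockade.}
By symmetry we may assume that $F$ is $y$-sparse. Apply (1) to $F$, then to $F[Y]$, and so on,
$\lceil y^{-1/2}\rceil$ times in all, stopping if the first outcome occurs. At least
$(1-12y^{1/2})|F|\ge|F|/2$ vertices remain at each stage, so the remaining graph is $2y$-sparse and (1)
does apply. If the first outcome never occurs, the sets $X$ form the desired blockade. This proves (2).

\medskip

Let $\delta$ be given by \ref{rodl} for $\vep=y_0$ and some graph not in $\cG$. Choose $f\ge a+1$ with
$y_0^f\le\delta$, and let $\tau=1/(30f)$. Let $\kappa(G)$ be the product of the clique number and the
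stability number of $G$. It suffices to prove that $\kappa(G)\ge|G|^\tau$ for all $G\in\cG'$, and we
use induction on $|G|$. If $|G|<y_0^{-3f}$ then $|G|^\tau<2$ and the claim is clear. Otherwise, let
$y$ be the smallest of the numbers $y_0,y_0^2,y_0^4,\ldots$ such that $|G|\ge y^{-3f}$ and $G$ has a
$y$-restricted induced subgraph $F$ with $|F|\ge y^f|G|$. Note that $|F|\ge y^{-2f}\ge2y^{-a}$.

If $|G|<y^{-6f}$, then $F$ has a clique or stable set of size at least
$$\frac{|F|}{y|F|+1}\ge\frac1{2y}\ge y^{-1/2}\ge|G|^\tau.$$
If $|G|\ge y^{-6f}$, then by the minimality of $y$ there is no $y^2$-restricted set of size at least
$y^{2f}|G|$. So (2) gives a complete or anticomplete $(y^{-1/2},y^{2f}|G|)$-blockade. Since $\kappa(G)$
is at least the sum of the values of $\kappa$ on the blocks, the inductive hypothesis yields
$$\kappa(G)\ge y^{-1/2}\left(y^{2f}|G|\right)^\tau\ge|G|^\tau.$$
This proves \ref{double}.~\bbox

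\section{Flipping edges}\label{flipping}

Let $H$ be a graph with a vertex $v$, and let $Q$ contain $H\setminus v$. If the new vertices of a
double of $Q$ are joined to each other just as the old ones are, then the double contains $H$, with
the root playing the part of $v$. So in an $H$-free double, some pair $u'w'$ must differ from $uw$. We
will show that after doubling many times, these discrepancies can be used to flip chosen pairs one at
a time, and that this produces $H$ after all.

We begin with a product Ramsey lemma, which is essentially one from~\cite{hzz}. A graph is {\em built
from $J$} if it can be obtained from copies of $J$ by repeated substitution.

\begin{thm}\label{ramsey}
Let $J$ be a graph with vertex set $[n]$, and let $q\ge1$ be an integer. There is a graph $Q$ built
from $J$ with the following property. For every $q$-colouring of the ordered pairs of distinct
vertices of $Q$, there are disjoint sets $X_1,\ldots,X_n\subseteq V(Q)$, each inducing a copy of $J$,
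such that for $1\le i<j\le n$:
\begin{itemize}
\item $X_i$ is complete to $X_j$ if $ij\in E(J)$, and anticomplete to $X_j$ otherwise; and
\item all pairs in $X_i\times X_j$ have the same colour.
\end{itemize}
\end{thm}
\Proof
Let $J^1=J$, and let $J^{m+1}$ be obtained by substituting $J^m$ for every vertex of $J$. Every
$m$-colouring of the vertices of $J^m$ yields a monochromatic copy of $J$. Indeed, for $m>1$, either
one of the substituted copies of $J^{m-1}$ omits the last colour and we use induction, or we can pick a
vertex of the last colour from each of them.

For $i=n,\ldots,1$, let $R_i$ be a copy of $J^m$ with $m=q^{n^2+|R_{i+1}|+\cdots+|R_n|}$. Let $Q$ be
obtained by substituting $R_i$ for each vertex $i$ of $J$. Given the colouring, choose
$X_1,\ldots,X_n$ in order, as follows. Label each $u\in V(R_i)$ with the colours of all pairs $(w,u)$
with $w\in X_1\cup\cdots\cup X_{i-1}$, and of all pairs $(u,w)$ with $w$ in one of
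$R_{i+1},\ldots,R_n$. Let $X_i\subseteq V(R_i)$ induce a copy of $J$ on which the label is constant.
For $i<j$, the colour of $(u,w)\in X_i\times X_j$ is independent of $u$ by the choice of $X_i$, and
independent of $w$ by the choice of $X_j$. This proves \ref{ramsey}.~\bbox

\begin{thm}\label{flip}
Let $H$ be a graph with at least two vertices, and let $v\in V(H)$. There exist a graph $Q_0$ built
from $H\setminus v$ and an integer $D\ge1$, such that whenever $Q_\ell$ is a double of $Q_{\ell-1}$ for
each $\ell\in[D]$, the graph $Q_D$ contains $H$.
\end{thm}
\Proof
Let $J=H\setminus v$, with vertex set $[n]$. Put $D=n^{2n}$, and let $Q_0$ be given by \ref{ramsey}
with $q=2^{4^D}$. Let $Q_1,\ldots,Q_D$ be successive doubles, with roots $r_1,\ldots,r_D$, and suppose
that $Q_D$ is $H$-free.

For $u\in V(Q_0)$ and $L\subseteq[D]$ we define a vertex $u(L)$ of $Q_D$. Let $u(\emptyset)=u$. If $L$
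has greatest element $\ell$, let $u(L)$ be the new vertex of $Q_\ell$ that corresponds to the vertex
$u(L\setminus\{\ell\})$ of $Q_{\ell-1}$. The definition of a double implies:

\step{1}{Let $u,w\in V(Q_0)$ be distinct, and let $L,L'\subseteq[D]$. If the greatest element of
$L\cup L'$ belongs to just one of $L,L'$, then deleting it does not change whether $u(L)$ and $w(L')$
are adjacent. In particular, if $L\cap L'=\emptyset$, then $u(L),w(L')$ are adjacent if and only if
$u,w$ are.}
Colour each ordered pair $(u,w)$ of distinct vertices of $Q_0$ with the set of all $(L,L')$ such that
$u(L)$ is adjacent to $w(L')$. There are at most $q$ colours. Let $X_1,\ldots,X_n$ be as in
\ref{ramsey}. For $i<j$, say that $(L,L')$ {\em flips} $(i,j)$ if, for $u\in X_i$ and $w\in X_j$,
exactly one of the pairs $uw$ and $u(L)w(L')$ is an edge. This does not depend on the choice of $u$
and $w$.

\step{2}{Let $\ell\in[D]$, and let $L_1,\ldots,L_n\subseteq[\ell-1]$ be pairwise disjoint. Then there
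exist $i<j$ such that $(L_i\cup\{\ell\},L_j\cup\{\ell\})$ flips $(i,j)$.}
Suppose not, and choose $u_i\in X_i$ for each $i$. The root $r_\ell$ is adjacent to exactly one of
$u_i(L_i)$ and $u_i(L_i\cup\{\ell\})$. So we may let $z_i$ be one of these two vertices, adjacent to
$r_\ell$ if and only if $iv\in E(H)$. By (1) and our assumption, $z_i,z_j$ are adjacent if and only if
$ij\in E(J)$. Then $r_\ell,z_1,\ldots,z_n$ induce a copy of $H$, a contradiction. This proves (2).

\step{3}{There exist $i<j$, a set $L\subseteq[D]$, and pairwise disjoint sets
$U_1,\ldots,U_n\subseteq[D]$, such that $(U_s,L)$ flips $(i,j)$ for each $s\in[n]$.}
We run the following process, starting with $L_1=\cdots=L_n=\emptyset$. At step $\ell=1,2,\ldots$,
choose $i<j$ as in (2), and record $i_\ell=i$ and $W_\ell=L_i\cup\{\ell\}$. Then delete all the
elements of $L_i$, and add $\ell$ to $L_j$. The sets $L_1,\ldots,L_n$ remain pairwise disjoint, and an
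element that has been deleted never returns. We stop as soon as one of the sets has $n^2$ elements.
Until then, the sum $\sum_{s=1}^n|L_s|\,n^{2(s-1)}$ is less than $D$. Each step increases this sum by
at least
$$n^{2(j-1)}-(n^2-1)n^{2(i-1)}\ge1,$$
so the process stops after at most $D$ steps.

Suppose that it stops with $|L_j|=n^2$, and let $L$ be this final set $L_j$. Let $\ell\in L$. No
element was deleted from $L_j$ after step $\ell$, so the value of $L_j$ just after that step was
$L\cap[\ell]$. Thus $(W_\ell,L\cap[\ell])$ flips $(i_\ell,j)$. Since $W_\ell\subseteq[\ell]$, it
follows from (1) that $(W_\ell,L)$ flips $(i_\ell,j)$. Moreover, $W_\ell$ consists of $\ell$, which is
never deleted, and the elements deleted at step $\ell$. So the sets $W_\ell$ $(\ell\in L)$ are pairwise
disjoint. As $|L|=n^2$, there are $n$ elements $\ell\in L$ with the same value $i$ of $i_\ell$. Their
sets $W_\ell$ serve as $U_1,\ldots,U_n$. This proves (3).

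\medskip

Let $X_i=\{u_1,\ldots,u_n\}$, where $s\mapsto u_s$ is a copy of $J$, and let $w\in X_j$. By (1) and
(3), for each $s\in[n]$ the vertex $w(L)$ is adjacent to exactly one of $u_s(\emptyset)$ and
$u_s(U_s)$. Let $z_s$ be one of these two vertices, adjacent to $w(L)$ if and only if $sv\in E(H)$.
Since $U_1,\ldots,U_n$ are pairwise disjoint, (1) shows that $s\mapsto z_s$ is a copy of $J$. So
$w(L),z_1,\ldots,z_n$ induce a copy of $H$, a contradiction. This proves \ref{flip}.~\bbox

\noindent{\bf Proof of \ref{transfer}.}\ \
We show by induction on $|H|$ that every non-null graph $H$ is unavoidable. This is trivial if $|H|=1$.
Let $|H|\ge2$ and $v\in V(H)$, and let $Q_0$ and $D$ be as in \ref{flip}. By the inductive hypothesis
and \ref{substitution}, $\cF_0=\{Q_0\}$ is unavoidable. For $\ell\in[D]$, let
$\cF_\ell=\cF_{\ell-1}^+$. By \ref{double}, $\cF_D$ is unavoidable. By \ref{flip}, every member of
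$\cF_D$ contains $H$, and so $H$ is unavoidable. This completes the induction.

Finally, choose a graph $H\notin\cG$. Every member of $\cG$ is $H$-free, and so $\cG$ has the \erh{}
property. This proves \ref{transfer}.~\bbox

\section{Concluding remarks}\label{remarks}

The statement that one would like in place of \ref{main} is that every tree has the \erh{} property,
and we have not proved this. The first open case is the subdivided claw with three legs of length two,
which is also the obstacle identified in~\cite{density5} for the weaker bound \ref{near}. Our argument
stops at outcome (a) of \ref{leaf}. There the candidates in $S$ are joined to a single vertex $\ell$.
To obtain a branch of length two, we would need them to be adjacent to exactly one end of an edge that
is anticomplete to $B^*$, and we do not know how to arrange that.

Nothing is lost, however, by working with diverse graphs. If $H$ has the \erh{} property, then by
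\ref{viral} every $H$-free graph $G$ has an $x^2$-restricted set of size at least $x^{2d}|G|$, and so
\ref{norestricted} implies that $H$ is forced. Together with \ref{criterion}, this gives:

\begin{thm}\label{equiv}
A graph has the \erh{} property if and only if it is forced.
\end{thm}

So \ref{conj} is equivalent to the assertion that every $H$-free graph has a polynomially large induced
subgraph in which at least half of the vertices have polynomially many near-twins.

The criterion \ref{criterion} also gives another proof of the theorem of Nguyen, Scott and
Seymour~\cite{density6} that graphs of bounded VC-dimension have the \erh{} property. By Haussler's
packing lemma~\cite{haussler}, the vertex set of a graph of VC-dimension at most $D$ can be partitioned
into $O(x^{-D})$ sets of pairwise near-twins. Such a graph is not $(x,K)$-diverse when $K=D+2$ and $x$
is small.

\begin{thebibliography}{99}

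\bibitem{aps} N. Alon, J. Pach and J. Solymosi, ``Ramsey-type theorems with forbidden subgraphs'',
{\em Combinatorica} {\bf 21} (2001), 155--170.

\bibitem{bfp} M. Buci\'c, J. Fox and H. T. Pham, ``Equivalence between Erd\H{o}s--Hajnal and
polynomial R\"odl and Nikiforov conjectures'', arXiv:2403.08303.

\bibitem{density1} M. Buci\'c, T. Nguyen, A. Scott and P. Seymour, ``Induced subgraph density. I. A
loglog step towards Erd\H{o}s--Hajnal'', {\em Int. Math. Res. Not.} (2024), 9991--10004.

\bibitem{ckos} M. Chudnovsky, R. Kim, S. Oum and P. Seymour, ``Unavoidable induced subgraphs in large
graphs with no homogeneous sets'', {\em J. Combin. Theory Ser. B} {\bf 118} (2016), 1--12.

\bibitem{EH77} P. Erd\H{o}s and A. Hajnal, ``On spanned subgraphs of graphs'', in {\em Contributions to
Graph Theory and its Applications} (Oberhof, 1977), 80--96.

\bibitem{EH89} P. Erd\H{o}s and A. Hajnal, ``Ramsey-type theorems'', {\em Discrete Appl. Math.}
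{\bf 25} (1989), 37--52.

\bibitem{fps} J. Fox, J. Pach and A. Suk, ``Erd\H{o}s--Hajnal conjecture for graphs with bounded
VC-dimension'', {\em Discrete Comput. Geom.} {\bf 61} (2019), 809--829.

\bibitem{fs} J. Fox and B. Sudakov, ``Induced Ramsey-type theorems'', {\em Adv. Math.} {\bf 219}
(2008), 1771--1800.

\bibitem{gyarfas} A. Gy\'arf\'as, ``Problems from the world surrounding perfect graphs'',
{\em Zastos. Mat.} {\bf 19} (1987), 413--441.

\bibitem{haussler} D. Haussler, ``Sphere packing numbers for subsets of the Boolean $n$-cube with
bounded Vapnik--Chervonenkis dimension'', {\em J. Combin. Theory Ser. A} {\bf 69} (1995), 217--232.

\bibitem{hjz} S. Huang, Y. Ju and Y. Zhou, ``Erd\H{o}s--Hajnal conjecture beyond five-vertex graphs'',
arXiv:2606.06258.

\bibitem{hzz} S. Huang, Y. Zhou and Y. Zhou, ``The Erd\H{o}s--Hajnal property for paths'',
arXiv:2611.01963.

\bibitem{ls} L. Lov\'asz and B. Szegedy, ``Regularity partitions and the topology of graphons'', in
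{\em An Irregular Mind}, Bolyai Soc. Math. Stud. {\bf 21} (2010), 415--446.

\bibitem{nguyen} T. H. Nguyen, ``Erd\H{o}s--Hajnal for excluding paths'', arXiv:2610.24887.

\bibitem{density4} T. Nguyen, A. Scott and P. Seymour, ``Induced subgraph density. IV. New graphs with
the Erd\H{o}s--Hajnal property'', arXiv:2307.06455.

\bibitem{density5} T. Nguyen, A. Scott and P. Seymour, ``Induced subgraph density. V. All paths
approach Erd\H{o}s--Hajnal'', arXiv:2307.15032.

\bibitem{density6} T. Nguyen, A. Scott and P. Seymour, ``Induced subgraph density. VI. Bounded
VC-dimension'', {\em Adv. Math.} {\bf 482} (2025), 110601.

\bibitem{density7} T. Nguyen, A. Scott and P. Seymour, ``Induced subgraph density. VII. The
five-vertex path'', {\em Proc. London Math. Soc.} {\bf 132} (2026), e70133.

\bibitem{rodl} V. R\"odl, ``On universality of graphs with uniformly distributed edges'',
{\em Discrete Math.} {\bf 59} (1986), 125--134.

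\end{thebibliography}

\end{document}
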